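\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[centering,width=6in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{Mlem}{Main Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathbf d}
\newcommand{\Oo}{\mathcal O}
\newcommand{\ee}{\mathbf e}

\begin{document}

\title[The curved Kakeya problem in codimension two]{The curved Kakeya problem \\ in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

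\begin{abstract}
Consider $\delta$-neighborhoods of smooth $(n-2)$-dimensional submanifolds of $\R^n$, taken from a family whose members are determined by a point and a tangent space. We prove that their union has almost maximal volume unless too many of them concentrate in a semialgebraic set of bounded complexity. In $\R^3$ this covers the geodesics of any Riemannian metric and the curves of any H\"ormander phase. The main step is a structure theorem: a set ruled by $n-1$ transverse families of curves is essentially a union of thickened hypersurfaces. We deduce the sharp $(n-1)$-linear volume estimate under the polynomial Wolff axioms in every dimension, and that Nikodym sets in real-analytic three-manifolds have dimension three. We also obtain a short independent proof of the theorem of Wang and Zahl and of its extension to codimension-two planes by Lai, Pang, Sethi and Wang.
\end{abstract}

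\maketitle
\tableofcontents

\section{Introduction}

Fix $n\geq3$. We write submanifolds of codimension two in $\R^n$ as graphs over $[0,1]^{n-2}$.

\begin{definition}\label{Def:transversal}
A \textit{transversal family} is a set $\mathcal G$ of smooth maps $\phi:[0,1]^{n-2}\to\R^2$ for which there are constants $C_j$ with
\[
\|\phi\|_{C^j}\leq C_j,\qquad
\|\phi-\psi\|_{C^j}\leq C_j\big(|\phi(t)-\psi(t)|+|D\phi(t)-D\psi(t)|\big)
\]
for all $\phi,\psi\in\mathcal G$, all $t$ and all $j$. A \textit{curved $\delta$-flake} is a set $F=\{(t,w):|w-\phi(t)|\leq\delta\}$ with $\phi\in\mathcal G$.
\end{definition}

Affine maps with bounded coefficients form a transversal family, and so does every small smooth perturbation of this family. When $n=3$, the solutions of any smooth equation $\ddot w=\Phi(t,w,\dot w)$ locally form one. This includes geodesics, and the curves attached to oscillatory integral operators of H\"ormander type.

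Let $\F$ be a finite set of flakes. A \textit{shading} $Y$ selects a measurable set $Y(F)\subset F$ for each $F\in\F$. Put
\[
U(\F,Y)=\bigcup_{F\in\F}Y(F),\qquad
\lambda(\F,Y)=\frac{\sum_\F|Y(F)|}{\sum_\F|F|},\qquad
\mu(\F,Y)=\frac{\sum_\F|Y(F)|}{|U(\F,Y)|}.
\]
Curved flakes can accumulate near a curved hypersurface, so convex sets cannot detect their concentration. We use instead
\[
\Delta_{E,\lambda}(\F)=\sup_S\ \frac1{|S|}\sum_{F\in\F:\ |F\cap S|\geq\lambda|F|}|F\cap S|,
\]
where $S$ ranges over the semialgebraic sets of positive measure described by at most $E$ polynomials of degree at most $E$. The \textit{polynomial Wolff axioms} of Guth and Zahl \cite{GZ} give $\Delta_{E,\lambda}(\F)\leq C_E\lambda^{-N}$ for a fixed $N$. Our main result is the following.

\begin{theorem}[Curved Kakeya in codimension two]\label{Thm:Main}
Let $\mathcal G$ be a transversal family and let $\eps>0$. There are $\eta>0$ and $E$ such that, for all small $\delta$, every set $\F$ of at most $\delta^{-10n}$ curved $\delta$-flakes and every shading with $\lambda(\F,Y)\geq\delta^\eta$ satisfy
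\[
|U(\F,Y)|\geq\delta^\eps\,\Delta_{E,\delta^\eps}(\F)^{-1}\,|\F||F|.
\]
In particular, the union has almost maximal volume if $\F$ obeys the polynomial Wolff axioms.
\end{theorem}

The factor $\Delta_{E,\delta^\eps}(\F)$ is the multiplicity forced by shadings of the form $F\cap S$. So the theorem says that no dense shading compresses the flakes much more than a semialgebraic one does. The flat case is already known, with convex sets in place of semialgebraic ones.

\begin{theorem}[Wang--Zahl \cite{WZ1,WZ2} for $n=3$; Lai--Pang--Sethi--Wang \cite{LPSW} for $n\geq4$]\label{Thm:flat}
Given $\eps>0$, there is $\eta>0$ with the following property for small $\delta$. Let $\F$ consist of $\delta$-neighborhoods of flat $(n-2)$-dimensional unit cubes in a fixed ball, and suppose that $\sum_{F\subset W}|F|\leq\delta^{-\eta}|W|$ for each convex set $W$. Then $\lambda(\F,Y)\geq\delta^\eta$ implies $|U(\F,Y)|\geq\delta^\eps|\F||F|$.
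\end{theorem}

We do not use Theorem~\ref{Thm:flat}, and we will deduce it from our argument in a few lines. The proof in \cite{LPSW} needs both the case $n=3$ and a reduction to sticky configurations modeled on \cite{GWZ}. Its authors ask whether that reduction can be avoided, and which other Kakeya-type problems can be reached. Our proof has no sticky case. Its only deep input is the $\eps$-improved planar Furstenberg estimate of Orponen and Shmerkin \cite{OS}.

The same proof gives a result about curves in every dimension. Fix constants $C_j$, and write $x_{-a}$ for $x$ with its $a$-th coordinate deleted. A \textit{$\delta$-tube of type $a$} is a set $\{x:x_a\in[0,1],\ |x_{-a}-\phi(x_a)|\leq\delta\}$, where $|\phi'|\leq1/(2n)$ and $\|\phi\|_{C^j}\leq C_j$ for all $j$. No other condition is imposed on the curves.

\begin{theorem}[Sets ruled by $n-1$ families]\label{Thm:multi}
For every $\eps>0$ there are $\eta>0$ and $E$ such that the following holds for small $\delta$. For $1\leq a\leq n-1$, let $\T_a$ be a nonempty set of at most $\delta^{-10n}$ $\delta$-tubes of type $a$. Let $U\subset\R^n$ be a set of finite measure such that, for each $a$,
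\[
\sum_{\T_a}|T\cap U|\geq\delta^\eta\sum_{\T_a}|T|
\qquad\text{and}\qquad
\sum_{\T_a}\chi_T\geq\frac{\delta^\eta}{|U|}\sum_{\T_a}|T\cap U|\quad\text{on }U.
\]
\begin{enumerate}[label={\rm(\Alph*)}]
\item For each $a$ we have $|U|\geq\delta^\eps\Delta_{E,\delta^\eps}(\T_a)^{-1}|\T_a||T|$.
\item Apart from a set of measure $\delta^\eta|U|$, the set $U$ is covered by sets
\[
S=\{(y,z):y\in Q,\ |z-\Psi(y)|<\rho\}\quad\text{with}\quad|N_\delta(U)\cap S|\geq\delta^\eps|S|.
\]
Here $Q\subset\R^{n-1}$ is an open cube of side at least $\delta^\eps$, $\Psi$ is a polynomial of degree at most $E$, $\rho\geq\delta$, and $N_\delta$ denotes the $\delta$-neighborhood.
\end{enumerate}
\end{theorem}

For $\delta^{-3}$ straight tubes in $\R^4$ that obey the polynomial Wolff axioms and meet trilinearly, Guth and Zahl \cite{GZ} proved the volume bound $\delta^{3/4+\eps}$. Part~(A) gives the optimal bound $\delta^\eps$. For $n=3$, Part~(B) is a discretized version of the principle that doubly ruled configurations lie on surfaces. It has content even when only two tubes pass through each point.

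\begin{theorem}[Nikodym sets in analytic three-manifolds]\label{Thm:Nikodym}
Every point of a real-analytic Riemannian three-manifold has a neighborhood $M_0$ with the following property. Let $\Omega\subset M_0$ have positive measure, and let $X\subset M_0$ be a Borel set. If every point of $\Omega$ lies on a geodesic of $M_0$ that meets $X$ in a set of positive length, then $\dim_HX=3$.
\end{theorem}

Minicozzi and Sogge \cite{MS} constructed smooth metrics with Nikodym sets of dimension $2$, so analyticity cannot be dropped. Sogge \cite{So} obtained the lower bound $7/3$ under a generic curvature condition.

Compression of curved Kakeya sets into surfaces was discovered by Bourgain \cite{Bo}. Recent partial results for curves appear in \cite{DGGZ,GGNSZ}. Nadjimzadah \cite{Na} lifts certain curved Kakeya sets to linear ones in higher dimensions, and records the expectation that curved counterexamples arise only for algebraic reasons. Theorem~\ref{Thm:Main} confirms this expectation for volume estimates in $\R^3$. Recent manuscripts of OpenAI announce the Kakeya maximal conjecture in $\R^3$ and the Kakeya set conjecture in $\R^4$ \cite{OAI}, as well as local smoothing, and hence Kakeya, in all dimensions (see \cite{Ku}). Those Kakeya statements concern straight tubes with separated directions, and we do not use them.

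\begin{rem}
We do not settle the linear problem under the polynomial Wolff axioms in codimension three or more. Theorem~\ref{Thm:Main} also excludes families with tangencies. We do not obtain the sharp dependence on $\lambda(\F,Y)$, and $\eta$ and $E$ come from a compactness argument.
\end{rem}

\subsection{Overview of the proof}
We argue by contradiction and follow one typical point $x$ of a limiting configuration. After a rescaling, two flakes through $x$ meet at a large angle. Take $n-2$ curves in the first flake and one in the second. Then $x$ is a random point on each of $n-1$ transverse curves. Our central result, Theorem~\ref{Thm:sheet}, says that such a point is an almost random point of a thickened polynomial hypersurface containing the curves. We call this hypersurface a \textit{sheet}.

Write $x=(y,z)\in\R^{n-1}\times\R$. Let $\kappa(u)$ measure how far $z$ is from being random, given $y$, at resolution $\delta^u$. Let $\delta^{T(u)}$ be the largest possible diameter of a sheet of thickness $\delta^u$. We prove two opposing statements about resolutions where $\kappa'(u)>0$.

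First, a small sheet can be extended at a proportional cost in thickness, so $T'(u)>0$. The constant must not depend on the degree of the sheet. For this we use the Jacobian argument of Katz and Rogers \cite{KR}.

Second, a sheet can be made much thinner at almost no cost in diameter, so $T'(u)=0$. To see this, we magnify a sheet at a typical $u$. In the limit the curves lie over the coordinate lines, and $\kappa$ is linear. In this flat model, $z$ is a polynomial in each variable separately, and we show that it is a polynomial jointly. This is a fractal relative of Journ\'e's lemma \cite{Jo}.

Several ideas come from earlier work. Sheets are curved versions of the grains of Katz, {\L}aba and Tao \cite{KLT}. Wang and Zahl \cite{WZ1} used radial projections to show that the slopes of grains vary regularly, and Lemma~\ref{Lem:slope} follows this idea. Working at typical scales is in the spirit of Hochman and Shmerkin \cite{HS}. According to the survey \cite{Xi}, the manuscripts \cite{OAI} also apply information-theoretic arguments to extremal configurations.

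\subsection{Organization of the paper}
Section~\ref{Sec:setup} sets up the language of coarse dimension. Sections~\ref{Sec:graphs} and~\ref{Sec:slopes} contain the lemmas about polynomial graphs and slopes, and Section~\ref{Sec:model} solves the flat model. Section~\ref{Sec:sheets} reduces Theorem~\ref{Thm:sheet} to two main lemmas, which are proved in Sections~\ref{Sec:ML1} and~\ref{Sec:ML2}. Section~\ref{Sec:finish} proves Theorems~\ref{Thm:Main} and~\ref{Thm:multi}, and Section~\ref{Sec:applications} proves Theorems~\ref{Thm:flat} and~\ref{Thm:Nikodym}. Appendix~\ref{Appendix} collects the semialgebraic tools and the input from \cite{OS}.

\section{Notation and Definitions}\label{Sec:setup}

\subsection{Ultralimits}
Fix a nonprincipal ultrafilter $\mathcal U$ on $\N$. We work in the ultrapower of $\R$, and $\delta$ is the class of a positive sequence tending to $0$. Exponents, degrees and complexities are standard numbers.

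Let $\nu(a)$ be the standard part of $\log|a|/\log\delta$. We write $a=\Oo(\delta^v)$ if $\nu(a)\geq v$, and $a\lessapprox b$ if $\nu(a/b)\geq0$. We write $a\approx b$ if $a\lessapprox b\lessapprox a$. A tuple is \textit{bounded} if it is $\Oo(1)$, and a polynomial is bounded if its coefficients are.

The symbol $\delta^v$ stands for a comparable power of $2$. Let $a^{[v]}$ be $a$ rounded down to a multiple of $\delta^v$ in each coordinate. The \textit{$v$-cube} of $a$ is the dyadic cube of side $\delta^v$ containing it. To bound or round a polynomial \textit{on a box}, we first rescale the box to the unit cube.

\subsection{Coarse dimension}
We use a countable language. It contains the ordered field operations, $\Z$, $\delta$, exponentiation, and the internal sets and functions describing the configuration. For each formula, it also contains the function giving the number of solutions in terms of the parameters.

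An \textit{object} is a finite tuple lying in a definable set of cardinality $\delta^{-O(1)}$. Polynomials and semialgebraic sets are identified with their coefficients. Roundings of bounded tuples are objects, as are definable functions of objects. For objects $a,b$, put
\[
\dd(a\mid b)=\inf\{-\nu(\#X):a\in X,\ X\text{ definable from }b\}.
\]
This is Hrushovski's coarse dimension. It behaves like entropy divided by $\log(1/\delta)$.

We say that $b$ \textit{determines} $a$ if $\dd(a\mid b)=0$. Two objects are \textit{equivalent over $b$} if each, together with $b$, determines the other. We say that $a$ and $c$ are \textit{independent over $b$} if $\dd(a\mid b,c)=\dd(a\mid b)$. A \textit{copy} of $a$ over $b$ is an object with the same type as $a$ over $b$. To \textit{work over $b$} is to add $b$ to every condition. Powers of $2$ of size $\delta^{O(1)}$ have dimension zero, and we silently work over those in use.

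We use four properties. For (D1) and (D3), see \cite{Hr} and \cite[Section~2]{BB}. Property (D2) is the definition, and (D4) is derived from \cite{OS} in the appendix.

\begin{enumerate}[label=(D\arabic*)]
\item $\dd(a,b\mid c)=\dd(b\mid c)+\dd(a\mid b,c)$, and $\dd(a\mid b,c)\leq\dd(a\mid c)$.
\item If $a$ lies in a set definable from $b$ with $\lessapprox\delta^{-v}$ elements, then $\dd(a\mid b)\leq v$. In particular, dimensions are Lipschitz functions of the precisions of the roundings involved.
\item A nonempty set $X$ of objects definable from $b$ has a \textit{generic} element $a$, meaning that $\dd(a\mid b)=-\nu(\#X)$. Every $a$ has a copy over $b$ that is independent over $b$ of any given object. If $a'$ is a copy of $a$, then for each $c$ there is $c'$ such that $(a',c')$ is a copy of $(a,c)$.
\item For $0<s<1$ there is $\eps>0$ with the following property. Let $v>0$, let $p$ be a bounded point of the plane, and let $\ell$ be a line through $p$ with bounded slope and intercept. Suppose that $\dd(p^{[w]}\mid b)\geq w-\eps v$ and $\dd(\ell^{[w]}\mid p,b)\geq sw-\eps v$ for $0\leq w\leq v$. Then $\dd(\ell^{[v]}\mid b)\geq(2s+\eps)v$.
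\end{enumerate}

An \textit{independent copy} is taken independent of all objects introduced so far. The following consequence of the definitions is used constantly: \textit{if $a$ is determined by $(b,c)$ and independent of $c$ over $b$, then $b$ determines $a$.} In particular,
\begin{equation}\label{Eq:agree}
a,a'\text{ independent over }b,\quad a-a'=\Oo(\delta^v)\quad\Longrightarrow\quad b\text{ determines }a^{[v]}.
\end{equation}

\subsection{Random points}
A bounded point $y\in\delta^P\Z^m$ has \textit{length} $P$. It is \textit{random over $b$} if $\dd(y\mid b)=mP$, in which case it is independent of $b$. It is \textit{random beyond $\tau$ over $b$} if $\dd(y\mid y^{[\tau]},b)=m(P-\tau)$. To \textit{zoom} to the $\tau$-cube is to work over $y^{[\tau]}$ and replace $y$ by $(y-y^{[\tau]})/\delta^\tau$.

In the unit cube, the $r$-neighborhood of an algebraic hypersurface of bounded degree has measure $O(r)$, by \cite{Wo}. Apply this to the boundary of a bounded semialgebraic set $X\subset\R^m$. We obtain
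\begin{equation}\label{Eq:count}
y\in X,\quad|X|\lessapprox\delta^a,\quad a\leq v\quad\Longrightarrow\quad\dd(y^{[v]}\mid X)\leq mv-a.
\end{equation}
Applying \eqref{Eq:count} to sublevel sets of a polynomial $R$ gives
\begin{equation}\label{Eq:generic}
y\text{ random over }R\quad\Longrightarrow\quad|R(y)|\approx\sup_{[0,1]^m}|R|.
\end{equation}

\subsection{Rescaled limits}\label{subsec:rescaled}
Let $\eps_j>0$ be standard numbers and $b_j$ objects. Consider sequences $a=(a_j)$ of objects with a fixed number of coordinates and with $\dd(a_j\mid b_j)=O(\eps_j)$. Define
\[
\dd^*(a\mid c)=\lim_{j\to\mathcal U}\frac{\dd(a_j\mid c_j,b_j)}{\eps_j},\qquad
\nu^*(a)=\lim_{j\to\mathcal U}\frac{\nu(a_j)}{\eps_j}.
\]
Rounding to precision $v$ now means rounding $a_j$ to precision $v\eps_j$. Copies are taken termwise. We call this the \textit{rescaled limit over $(b_j)$}. The chain rule, the counting bounds, the existence of copies and (D4) all pass to it termwise. Sections~\ref{Sec:graphs}--\ref{Sec:model} use nothing else, so their results also hold in every rescaled limit.

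\section{Polynomial graphs through a random point}\label{Sec:graphs}

In this section $y\in\R^m$ has length $P$, the number $z$ is bounded, and
\begin{equation}\label{Eq:kappa}
\kappa(u)=u-\dd(z^{[u]}\mid y),\qquad u\geq0.
\end{equation}
This function is nondecreasing and $1$-Lipschitz. Call $u>0$ \textit{rising} if $\kappa(v)<\kappa(u)$ for all $v<u$. Each rising point is a limit from the left of points where $\kappa'>0$, and these can be chosen outside any given null set.

The first lemma is a form of the restricted projection theorem for the moment curve; compare \cite{GGW,Za}. We give a direct proof.

\begin{lem}[The point determines the graph]\label{Lem:determine}
Let $y$ be random over a bounded polynomial $\Psi$. Suppose that $u<P$ is rising and $z=\Psi(y)+\Oo(\delta^u)$. Then $(y,z^{[u]})$ determines $\Psi^{[u]}$. Consequently $\dd(\Psi^{[u]})=u-\kappa(u)$.
\end{lem}

\begin{proof}
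We may assume that $z=\Psi(y)$. We may also assume that $m=1$. Indeed, for an integer vector $\omega$, work over the line through $y$ with direction $\omega$ and restrict $\Psi$ to this line. This leaves $\kappa$ unchanged, and finitely many such restrictions recover $\Psi$.

Write $t=y$, $f=\Psi$ and $J_i(v)=f^{(i)}(t)^{[v]}$. We prove the following by induction on $k\geq1$.

\smallskip
\noindent$(A_k)$ \textit{If $u<P$ is rising and $\sigma>0$, then $t$, $J_0(u)$ and the $J_j(u-j\sigma)$ with $j\geq k$ determine $J_i(u-i\sigma)$ for every $i<k$.}
\smallskip

The statement $(A_1)$ is trivial. The lemma follows from $(A_k)$ with $k>\deg f$ by letting $\sigma\to0$. Assume $(A_k)$. For rational $\sigma>0$ and $u^*<P$, put
\[
W=\big(t,(J_j(u^*-j\sigma))_{j>k}\big),\qquad H(u,v)=\dd(J_0(u),J_k(v)\mid W).
\]
We claim that $\partial_vH(u,v)=0$ whenever $u<u^*$, $\kappa'(u)>0$, $0<v<u-k\sigma$, and $H$ is differentiable at $(u,v)$. By Rademacher's theorem and continuity, the claim gives $H(u,u-k\sigma)=H(u,0)$ for every rising $u<u^*$. Letting $u^*\downarrow u$ and using $(A_k)$, we obtain $(A_{k+1})$.

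To prove the claim, put $s=(u-v)/k>\sigma$. Let $\eta\downarrow0$ through values for which $u+k\eta$ is rising. Let $R$ consist of $t^{[s]}$ and the derivatives $f^{(i)}(t^{[s]})$, rounded to precision $u-is$ for $i\leq k$ and to precision $u^*-i\sigma$ for $i>k$. By Taylor's formula and $(A_k)$, the pair $(R,t)$ is equivalent to $(W,J_0(u),J_k(v))$.

Let $f_0$ be the polynomial with these rounded derivatives, and let $\theta=(t-t^{[s]})/\delta^s$. Then
\[
\delta^{-v-s}(f-f_0)^{(k-1)}(t)=\alpha+\beta\theta+\Oo(\delta^{s-\sigma}),
\]
where $\alpha,\beta$ are bounded and determined by $(f,t^{[s]})$. Work over $R$. Then $\theta$ is random over $L=(\alpha,\beta)^{[\eta]}$. Over $\theta$, the value $X=(\alpha+\beta\theta)^{[\eta]}$ is equivalent to $J_{k-1}(v+s+\eta)$, and $\beta^{[\lambda]}$ is equivalent to $J_k(v+\lambda)$ for $0\leq\lambda\leq\eta$. For some $\gamma<1$ we have
\begin{equation}\label{Eq:window}
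\dd(X\mid\theta)\leq\gamma\eta+o(\eta),\qquad
\dd(\beta^{[\lambda]}\mid\theta,X)=\lambda\,\partial_vH+o(\eta).
\end{equation}
For $k=1$ this holds with $\gamma=1-\kappa'(u)$, by differentiability of $H$. For $k\geq2$, apply $(A_k)$ with parameters $(u+k\eta,s+\eta)$ and with parameters $(u,s-2\eta/k)$. This shows that, over $\theta$, each of $J_0(u+k\eta)$ and $J_k(v+2\eta)$ determines $X$. Hence
\[
\dd(X\mid\theta)\leq H(u+k\eta,v)+H(u,v+2\eta)-H(u+k\eta,v+2\eta)-H(u,v)=o(\eta),
\]
and \eqref{Eq:window} follows again.

Let $L'=(\alpha',\beta')$ be an independent copy of $L$ over $(\theta,X)$. Put $\lambda=\min\{\eta,\nu(\beta-\beta')\}$. The two lines locate $\theta$ to precision $\eta-\lambda$, so
\[
2\dd(L)+\dd(\theta)-\dd(X\mid\theta)=\dd(L,L',\theta)\leq2\dd(L)+\dd(\theta)-(\eta-\lambda).
\]
Thus $\lambda\geq(1-\gamma)\eta-o(\eta)$. By \eqref{Eq:agree}, $(\theta,X)$ determines $\beta^{[\lambda]}$. Now \eqref{Eq:window} forces $\partial_vH=0$.
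\end{proof}

The next lemma compares two graphs. It is essential that its bound does not depend on their degrees.

\begin{lem}[Two graphs]\label{Lem:two}
Let $\Psi,G$ be bounded polynomials such that $y$ is random over $\Psi$ and $\dd(y\mid G)\geq mP-e$. Let $u<P$ and $c>0$. Suppose that $\Psi(y)$ and $G(y)$ both equal $z+\Oo(\delta^u)$, and that
\begin{equation}\label{Eq:steep}
\kappa(u)-\kappa(v)\geq c(u-v)\qquad(0\leq v\leq u).
\end{equation}
Then $G-\Psi=\Oo(\delta^u)$ on $B(y,\delta^{e/c})$.
\end{lem}

\begin{proof}
The size of $G-\Psi$ on the $\sigma$-cube of $y$ is $\approx\delta^{\varphi(\sigma)}$, where
\[
\varphi(\sigma)=\min_\beta\big[\nu(\partial^\beta(G-\Psi)(y))+|\beta|\sigma\big].
\]
Let $\sigma^*\leq u$ be the least $\sigma\geq0$ with $\varphi(\sigma)\geq u$. We must show that $\sigma^*\leq e/c$. On $[0,\sigma^*]$ the function $\varphi$ is concave and piecewise linear, with positive integer slopes. Put $\Gamma(\sigma)=m\sigma-\dd(y^{[\sigma]}\mid G)$. This function is nondecreasing and at most $e$. We claim that
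\begin{equation}\label{Eq:loss}
\Gamma'(\sigma)\geq\kappa'(\varphi(\sigma))\qquad\text{for almost every }\sigma\in(0,\sigma^*).
\end{equation}

Take $\sigma$ inside a linear piece of slope $k$, such that $v=\varphi(\sigma)$ has $\kappa'(v)>0$. Put $\Psi_0=\Psi^{[v]}$. Let $W$ consist of $y^{[\sigma]}$ and the rounding of $\Psi$ to precision $v$ on the $\sigma$-cube. By Lemma~\ref{Lem:determine}, $(W,y)$ determines $\Psi_0$. As $y$ is independent of $\Psi$ over $W$, already $W$ determines $\Psi_0$. Since $v=\varphi(\sigma)$, it follows that $(G,y^{[\sigma]})$ determines $\Psi_0$.

Zoom to the $\sigma$-cube. The nonconstant Taylor coefficients of $\delta^{-v}(\Psi-\Psi_0)$ become $\Oo(\delta^\sigma)$. Among the Taylor coefficients of $\delta^{-v}(G-\Psi)$ at $y$, one of order $k$ is $\approx1$, and those of the other orders are $\Oo(\delta^\eta)$ for small $\eta>0$. So some derivative $R$ of $\delta^{-v}(G-\Psi_0)$ of order $k-1$ has $|\nabla R(y)|\approx1$. The set where $|\nabla R|\gtrapprox1$ and $R$ lies in a given interval of length $\delta^\eta$ has measure $\lessapprox\delta^\eta$. By \eqref{Eq:count},
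\[
\Gamma(\sigma+\eta)-\Gamma(\sigma)\geq\eta-\dd\big(R(y)^{[\eta]}\mid G,y^{[\sigma]}\big).
\]
If $k\geq2$, then $R(y)=\Oo(\delta^\eta)$ and the last term vanishes. If $k=1$, then $R(y)=\delta^{-v}(\Psi-\Psi_0)(y)+\Oo(\delta^{u-v})$. So $R(y)^{[\eta]}$ is determined by $(\Psi^{[v+\eta]},y^{[\sigma]})$ when $\eta$ is small. Choose $v+\eta$ rising. By Lemma~\ref{Lem:determine}, the last term is at most $\eta-\kappa(v+\eta)+\kappa(v)$. This proves \eqref{Eq:loss}.

Let $w=(\varphi^{-1})'$ on $[\varphi(0),u]$, and $w=0$ on $[0,\varphi(0))$. Then $w$ is nondecreasing, so it is a positive combination of indicators of intervals $[v,u]$. By \eqref{Eq:loss} and \eqref{Eq:steep},
\[
e\geq\int_0^u\kappa'w\geq c\int_0^uw=c\sigma^*.\qedhere
\]
\end{proof}

\section{Regularity of slopes}\label{Sec:slopes}

We begin with a version of the radial projection theorem of Orponen, Shmerkin and Wang \cite{OSW}, whose bootstrapping idea we follow. This is the only place where (D4) is used.

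\begin{lem}\label{Lem:radial}
Let $p,p'$ be independent bounded points of the plane, whose first coordinates are random of length $P$. Let $\ell$ be the line through them and $\rho$ its slope. Put $v_0=\sup\{v:\dd(\ell^{[v]})=0\}$. If $v_0<\infty$, then $\dd(\rho^{[v_0+v]}\mid p)=v$ for $0\leq v\leq P$.
\end{lem}

\begin{proof}
The first coordinates differ by $\approx1$, so $\ell$ is bounded. Subtract the affine function $\ell^{[v_0]}$ from the second coordinate and divide by $\delta^{v_0}$. This reduces us to $v_0=0$. Put $a(v)=\dd(\ell^{[v]})$ and $\sigma(v)=\dd(\ell^{[v]}\mid p)=\dd(\rho^{[v]}\mid p)$.

We first show that $a(v)\leq2\sigma(v)$. Let $q=p'^{[v]}$, let $q'$ be an independent copy of $q$ over $\ell^{[v]}$, and put $\lambda=\min\{v,\nu(q-q')\}$. Then $\dd(q'\mid q)\leq\dd(q)-\lambda$ and $\dd(\ell^{[v]}\mid q,q')\leq\lambda$. Therefore
\[
a(v)+2\dd(q\mid\ell^{[v]})=\dd(\ell^{[v]},q,q')\leq2\dd(q).
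\]
Since $\dd(q\mid\ell^{[v]})\geq\dd(q\mid p)-\sigma(v)=\dd(q)-\sigma(v)$, the inequality follows.

In particular $\sigma(v)>0$ for $v>0$. By \eqref{Eq:agree}, an independent copy of $\ell$ over $p$ meets $\ell$ at an angle $\approx1$. Hence $v\leq\dd(p^{[v]})\leq2a(v)\leq4\sigma(v)$, and $s=\inf_{0<v\leq P}\sigma(v)/v$ is at least $1/4$. If $s<1$, then (D4) gives $2\sigma(v)\geq a(v)\geq(2s+\eps)v$ for all $v$. This contradicts the definition of $s$.
\end{proof}

\begin{lem}\label{Lem:slope}
For all $M,\eta>0$ there is $s>0$ with the following property. Let $t$ have length at least $3s$, let $H,q$ have length $s$, let $\xi$ be bounded, and let $F$ be a bounded polynomial with
\[
F(t)=q+\xi H+\Oo(\delta^s).
\]
Suppose that, for some $\gamma<1$,
\begin{enumerate}[label={\rm(\alph*)}]
\item $t$ is random over $(H,F)$;
\item $t$ determines $\xi$;
\item $H$ is random over $(t,q)$;
\item $\dd(q^{[v]}\mid t)=\gamma v$ for $0\leq v\leq s$.
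\end{enumerate}
Then $\xi=\phi(t)+\Oo(\delta^M)$ for a polynomial $\phi$ that is bounded on the $\eta$-cube of $t$ and determined by $t^{[\eta]}$.
\end{lem}

\begin{proof}
By (c) and (d), $\dd(F(t)^{[v]}\mid t,H)=\gamma v$. So Lemma~\ref{Lem:determine}, applied over $H$, shows that
\begin{equation}\label{Eq:Fdet}
(t,H,q^{[v]})\text{ determines }F^{[v]}\qquad(v\leq s).
\end{equation}
Put $s_i=s/(i+1)!$. We construct bounded numbers $\xi_0=\xi,\xi_1,\xi_2,\dots$, all determined by $t$, such that $q_i=F^{(i)}(t)-\xi_iH$ satisfies
\begin{equation}\label{Eq:qi}
(t,q^{[v]})\text{ determines }q_i^{[v]}\qquad(v\leq s_i).
\end{equation}
This is clear for $i=0$. In general it suffices to show that $(t,q)$ determines $q_i^{[s_i]}$, by \eqref{Eq:Fdet} and the independence of $H$ from $(t,q)$.

Suppose that $\xi_0,\dots,\xi_i$ have been constructed, and let $0<r\leq s_{i+1}$. Take an independent copy $t'$ of $t$ over $(H,F,t^{[r]})$, together with corresponding $q',\xi_j',q_j'$. By (a), $t'$ is independent of $(H,F,t)$ over $t^{[r]}$. Thus $|t'-t|\approx\delta^r$, and $H$ is random over $W=(t,t',q)$. By (d),
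\begin{equation}\label{Eq:thin}
\dd(q'^{[b]}\mid q'^{[a]},W)\leq\gamma(b-a)\qquad(0\leq a\leq b\leq s).
\end{equation}

Let $\phi_i$ be the polynomial of degree $i$ with derivatives $\xi_0,\dots,\xi_i$ at $t$. Taylor's formula and \eqref{Eq:qi} give
\[
q'=Q+(\phi_i(t')-\xi')H+\Oo(\delta^{(i+1)r}),
\]
where $W$ determines $Q$. If $a=\nu(\phi_i(t')-\xi')$ were less than $b=(i+1)r$, then the left side of \eqref{Eq:thin} would equal $b-a$. Hence
\begin{equation}\label{Eq:Taylor}
\xi'=\phi_i(t')+\Oo(\delta^{(i+1)r}),\qquad\text{and }W\text{ determines }q'^{[(i+1)r]}.
\end{equation}
Now take $r=s_{i+1}$ and put $\rho=(\xi_i'-\xi_i)/(t'-t)$. Then
\begin{equation}\label{Eq:difference}
q_i'=q_i+(t'-t)\big(F^{(i+1)}(t)-\rho H\big)+\Oo(\delta^{2r}).
\end{equation}

\textbf{The case $i\geq1$.} By \eqref{Eq:Taylor} and \eqref{Eq:qi}, $W$ determines $q_i'^{[2r]}$. So it determines $(F^{(i+1)}(t)-\rho H)^{[r]}$. Since $H$ is random over $W$, the number $\rho$ is bounded.

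Take an independent copy $(t'',\rho'')$ of $(t',\rho)$ over $(H,F,t,q)$. Then $(W,t'')$ determines $((\rho-\rho'')H)^{[r]}$, while $H$ is random over $(W,t'')$. So $\rho-\rho''=\Oo(\delta^r)$. As $t'$ and $t''$ are independent over $t$, \eqref{Eq:agree} shows that $t$ determines $\xi_{i+1}=\rho^{[r]}$. Finally, $q_{i+1}^{[r]}$ is determined by $W$ and is independent of $t'$ over $(t,q)$. So $(t,q)$ determines it.

\textbf{The case $i=0$.} By \eqref{Eq:Taylor} and \eqref{Eq:agree}, $t^{[r]}$ determines $\xi^{[r]}$. Over $t^{[r]}$, apply Lemma~\ref{Lem:radial} to the points $(t,\xi)$ and $(t',\xi')$, translated by $-(t^{[r]},\xi^{[r]})$ and dilated by $\delta^{-r}$. Put $v_1=\min\{v_0,r\}$. There is an affine function $\psi$, determined by $t^{[r]}$, with $\xi=\psi(t)+\Oo(\delta^{r+v_1})$. Its slope $\rho_0$ satisfies $\rho=\rho_0+\Oo(\delta^{v_1})$.

We have $q=(F-H\psi)(t)+\Oo(\delta^{r+v_1})$. Lemma~\ref{Lem:determine} on the $r$-cube therefore shows that $(t,q)$ determines
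\[
c_0=(F'(t)-\rho_0H)^{[v_1]}.
\]
If $v_1=r$, we can take $\xi_1=\rho_0$.

Suppose instead that $b=r-v_0>0$. Put
\[
\theta=\big(\delta^{-v_0}(\rho-\rho_0)\big)^{[s]},\qquad\alpha=\delta^{-v_0}(F'(t)-\rho_0H-c_0).
\]
By Lemma~\ref{Lem:radial}, $\theta$ is random over $t$, and hence over $(t,H,F)$. By \eqref{Eq:difference}, $(\alpha-\theta H)^{[v]}$ is equivalent over $W$ to $q'^{[r+v_0+v]}$ for $v\leq b$. So its dimension over $W$ grows with slope at most $\gamma$, by \eqref{Eq:thin}. The same holds over $(t,q,\theta)$, because $t'$ is independent of $(H,F)$ over $(t,q,\theta)$. Apply Lemma~\ref{Lem:determine} over $(t,q)$ to the line $\theta\mapsto\alpha-\theta H$. It gives $b=\dd(H^{[b]}\mid t,q)\leq\gamma b$, a contradiction.

This completes the construction. Choose $i$ with $(i+1)\eta\geq M$, then $s$ with $s_{i+1}\geq\eta$, and use \eqref{Eq:Taylor} with $r=\eta$. We get $\xi'=\phi_i(t')+\Oo(\delta^M)$. Here $t'$ determines $\xi'$ and is random beyond $\eta$ over $\phi_i$. Let $\phi$ be $\phi_i$ rounded to precision $M$ on the $\eta$-cube. By Lemma~\ref{Lem:determine} with $\kappa(v)=v$, it is determined by $t^{[\eta]}$. Since $\xi=\phi_i(t)$, we are done.
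\end{proof}

\section{The flat model}\label{Sec:model}

\begin{proposition}\label{Prop:model}
For all $m\geq1$ and $M,\eta>0$, the following holds if $P$ is large enough. Let $y\in\R^m$ and $z\in\R$ have length $P$, and let $f_1,\dots,f_m$ be bounded polynomials in one variable. Put $\ell_a=(y_{-a},f_a)$. Suppose that, for each $a$, $y_a$ is random over $\ell_a$ and $z=f_a(y_a)+\Oo(\delta^P)$. Suppose also that, for some $\gamma<1$,
\[
\dd(z^{[v]}\mid y)=\gamma v\qquad(0\leq v\leq P).
\]
Then $z=G(y)+\Oo(\delta^M)$ for a polynomial $G$ that is bounded on the $\eta$-cube of $y$ and is determined by $(\ell_a,y^{[\eta]})$ for every $a$.
\end{proposition}

The threshold for $P$ does not depend on the degrees of the $f_a$.

\begin{proof}
We induct on $m$. For $m=1$ take $G=f_1$. Otherwise write $y=(t,h)$ with $t=y_1$, and put $f=f_1$ and $\ell=\ell_1=(h,f)$.

Apply the induction hypothesis over $t$, with parameters $P_1$ and $\eta/2$. Here $P_1$ is large, and $P$ is large in terms of $P_1$. We obtain a polynomial $g$ with $z=g(h)+\Oo(\delta^{P_1})$, which is determined by $(\ell_a,h^{[\eta/2]})$ for each $a\geq2$. Zoom to the $\eta/2$-cube of $h$. Each coordinate of $h$ is then random over $(t,g)$ and the other coordinates, so $h$ is random over $(t,g)$. By Lemma~\ref{Lem:determine} over $t$,
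\begin{equation}\label{Eq:gdet}
(t,h,z^{[v]})\text{ determines }g^{[v]}\qquad(v\leq P_1).
\end{equation}
Replace $g$ by $g^{[P_1]}$, so that $(\ell,t)$ determines $g$. Let $g_\beta=\partial^\beta g(h)/\beta!$.

\textbf{Step (i): ribbons.} Let $k\geq1$ and $s>0$, with $(k+1)s\leq P_1$. Suppose that for $|\beta|<k$ there are bounded polynomials $\phi_\beta$, determined by $\ell$, such that $\phi_0=f$ and
\begin{equation}\label{Eq:jets}
g_\beta=\phi_\beta(t)+\Oo(\delta^{(k+1)s}).
\end{equation}
Put $\Psi(t',h')=\sum_{|\beta|<k}\phi_\beta(t')(h'-h)^\beta$. Let $B$ consist of $h^{[s]}$ and the rounding of $\Psi$ to precision $ks$ on the product of $[0,1]$ with the $s$-cube of $h$. Clearly $\ell$ determines $B$. We claim that
\begin{equation}\label{Eq:ribbon}
B\text{ and }(h^{[s]},g^{[ks]})\text{ are equivalent over }t.
\end{equation}

Let $h^*$ be an independent copy of $h$ over $(t,g,h^{[s]})$. It is random beyond $s$ over all previous objects, so $t$ is random over $(\ell,h^*)$. Also
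\[
\Psi(t,h^*)=g(h^*)+\Oo(\delta^{ks}),\qquad\dd(g(h^*)^{[v]}\mid t,h^*)=\gamma v\quad(v\leq ks).
\]
By Lemma~\ref{Lem:determine} over $h^*$, the object $(t,g^{[ks]},h^*)$ determines $\Psi(\cdot,h^*)^{[ks]}$. Take as many independent points $h^*$ as there are monomials of degree less than $k$. On the $s$-cube their interpolation determinant is $\approx1$, by \eqref{Eq:generic}. So these points and $(t,g^{[ks]})$ determine $B$. By independence, $(t,g^{[ks]},h^{[s]})$ determines $B$.

It follows that $h$ is random beyond $s$ over $(t,g,B)$. By \eqref{Eq:gdet}, $(t,h,B)$ determines $g^{[ks]}$, and hence so does $(t,B)$. This proves \eqref{Eq:ribbon}.

\textbf{Step (ii): the Taylor coefficients are polynomials in $t$.} We prove the following by induction on $k=|\beta|$. For all $M',\eta'>0$, if $P_1$ is large enough, then $g_\beta=\phi_\beta(t)+\Oo(\delta^{M'})$, where $\phi_\beta$ is a polynomial bounded on the $\eta'$-cube of $t$ and determined by $(\ell,t^{[\eta']})$.

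For $k=0$ take $\phi_0=f$. Let $k\geq1$, and let $s$ be given by Lemma~\ref{Lem:slope} for $(M',\eta'/2)$. After zooming to the $\eta'/2$-cube of $t$, the induction hypothesis provides \eqref{Eq:jets}. Fix a nonzero $\omega\in\Z^{m-1}$, and an integer linear map $\pi$ with kernel $\R\omega$.

Let $p$ be the tuple of $t,h,z,f,g$ and the $\phi_\beta$ with $|\beta|<k$. It is equivalent to $(\ell,t)$. Take an independent copy $\bar p$ of $p$ over $(t,B,g^{[ks]},\pi h)$, and mark its entries with bars. Then $\bar h=h+\Delta\omega$ with $\Delta=\Oo(\delta^s)$, and $\bar g-g=\Oo(\delta^{ks})$. Define
\[
H=\Big(\frac{\Delta}{\delta^s}\Big)^k,\quad
F=\frac{\bar f-\Psi(\cdot,\bar h)}{\delta^{ks}},\quad
q=\frac{(\bar g-g)(h)}{\delta^{ks}},\quad
\xi=\sum_{|\beta|=k}g_\beta\omega^\beta,
\]
and round $H,F,q$ to precision $s$. The polynomial $F$ is bounded, because $\bar f=\bar\Psi(\cdot,\bar h)$ and the two copies share $B$. Modulo $\Oo(\delta^{(k+1)s})$ we have
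\[
\bar f(t)=\bar g(\bar h)=g(\bar h)+(\bar g-g)(h),\qquad g(\bar h)=\Psi(t,\bar h)+\xi\Delta^k.
\]
So $F(t)=q+\xi H+\Oo(\delta^s)$. We verify the hypotheses of Lemma~\ref{Lem:slope} over $\ell$.

For (a), use \eqref{Eq:ribbon} and the randomness of $t$ over $\ell$:
\[
\dd(\bar\ell\mid\ell,t)=\dd(\ell\mid t,B,\pi h)=\dd(\ell\mid B,\pi h)\geq\dd(\bar\ell\mid\ell).
\]
Hence $t$ is random over $(\ell,\bar\ell)$, which determines $(H,F)$. Property (b) holds because $(\ell,t)$ determines $g$.

For (c), recall that $h$ is random beyond $s$ over $(t,g,B)$. Therefore $\Delta/\delta^s$ is random over $(p,\bar g)$, and so is $H$. The pair $(p,\bar g)$ determines $q$. This gives (c), and it also shows that $\bar h$ is independent of $q$ over $p$. Hence, for $v\leq s$,
\[
\dd(q^{[v]}\mid p)=\dd(\bar z^{[ks+v]}\mid p,\bar h)=\dd(z^{[ks+v]}\mid t,h,B)=\gamma v.
\]
In the last step we used that $B$ and $z^{[ks]}$ are equivalent over $(t,h)$, by \eqref{Eq:gdet} and \eqref{Eq:ribbon}. This is (d).

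Lemma~\ref{Lem:slope} now gives the required approximation for $\xi$. Each $g_\beta$ with $|\beta|=k$ is a rational combination of the numbers $\xi$ for finitely many $\omega$. This closes the induction.

\textbf{Step (iii): conclusion.} Take $s=\eta/2$ and $k$ with $ks\geq M$. By Step~(ii), \eqref{Eq:jets} holds after zooming to the $\eta$-cube of $t$. Let $G$ be the rounded polynomial in $B$. Then $z=G(y)+\Oo(\delta^M)$. Both $\ell$ and $(t,g,h^{[s]})$ determine $G$, by Step~(i). Undoing the zooms gives the proposition.
\end{proof}

\section{Sheets and two main lemmas}\label{Sec:sheets}

From now on $m=n-1$ and $P=2n$. Fix $0<\tau_0<1$.

\begin{definition}
A \textit{ruled point} is an object $p=(x,(A_a,t_a)_{a=1}^m)$, where $x=(y,z)\in\R^m\times\R$ and $t_a\in[0,1]$ have length $P$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $A_a$ includes a bounded polynomial curve $\gamma_a=(\alpha_a,\beta_a):\R\to\R^m\times\R$, and $\gamma_a(t_a)=x+\Oo(\delta^P)$.
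\item $t_a$ is random beyond $\tau_0$ over $A_a$.
\item $|\det(\dot\alpha_1(t_1),\dots,\dot\alpha_m(t_m))|\approx1$.
\end{enumerate}
Let $\tau_0<\tau<2$ and $0\leq u\leq1$. An object is \textit{$\tau$-stable} if it is determined by $(A_a,t_a^{[\tau]})$ for every $a$. A \textit{$(\tau,u)$-sheet} is a $\tau$-stable polynomial $\Psi$, bounded on the $\tau$-cube of $y$, with $z=\Psi(y)+\Oo(\delta^u)$.
\end{definition}

Fix a ruled point, let $D$ bound the degrees of its curves, and define $\kappa$ by \eqref{Eq:kappa}. Since $|\dot\alpha_a(t_a)|\approx1$, the roundings $y^{[\sigma]}$ and $t_a^{[\sigma]}$ are equivalent over $A_a$. The next lemma is a form of the multilinear Kakeya inequality \cite{BCT}, and we prove it by Guth's method \cite{Gu}.

\begin{lem}\label{Lem:multilinear}
If $B$ is $\tau$-stable, then $y$ is random beyond $\tau$ over $B$.
\end{lem}

\begin{proof}
Let $V$ be the matrix with columns $\dot\alpha_a(t_a)$, rounded to a small precision $\eta<\tau$. Then $\dd(V)\leq m^2\eta$. Put $w=V^{-1}y$. For $\tau\leq\sigma\leq P-\eta$, the object $(A_a,V,y^{[\sigma]})$ determines $B$ and $w_{-a}^{[\sigma+\eta]}$. Hence
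\begin{align*}
\dd(y^{[\sigma+\eta]}\mid y^{[\sigma]},B,V)
&\geq\sum_a\dd(w_a^{[\sigma+\eta]}\mid w_{-a}^{[\sigma+\eta]},y^{[\sigma]},B,V)\\
&\geq\sum_a\dd(t_a^{[\sigma+\eta]}\mid t_a^{[\sigma]},A_a,V).
\end{align*}
Summing over $\sigma=\tau,\tau+\eta,\dots$ gives $\dd(y\mid y^{[\tau]},B)\geq m(P-\tau)-O(\eta)$. Let $\eta\to0$.
\end{proof}

Let $\Psi$ be a $(\tau,u)$-sheet. By \eqref{Eq:generic}, it contains the curves:
\begin{equation}\label{Eq:contains}
\beta_a(t)-\Psi(\alpha_a(t))=\Oo(\delta^u)\qquad(|t-t_a|\leq\delta^\tau).
\end{equation}
Rounding $\Psi$ to precision $u$ on the $\tau$-cube gives another $(\tau,u)$-sheet, which we call \textit{rounded}. If $\Psi$ is rounded and $u$ is rising, then Lemmas~\ref{Lem:multilinear} and~\ref{Lem:determine} show that
\begin{equation}\label{Eq:sheetdet}
\Psi\text{ and }z^{[u]}\text{ are equivalent over }y,\qquad
\dd(y,z^{[u]})=\dd(y^{[\tau]},\Psi)+m(P-\tau).
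\end{equation}
Define
\[
T(u)=\inf\{\tau>\tau_0:\text{a }(\tau,u)\text{-sheet exists}\}.
\]
This function is nondecreasing. The constant $z^{[u]}$ shows that $T(u)\leq\max\{u,\tau_0\}$.

\begin{Mlem}\label{ML1}
If $\kappa'(u)>0$ and $T(u)>\tau_0$, then there is $C$ such that $T(u-C\eps)\leq T(u)-\eps$ for all small $\eps>0$.
\end{Mlem}

\begin{Mlem}\label{ML2}
The set of $u\in(0,1)$ with $\kappa'(u)>0$ and $T'(u)>0$ has measure zero.
\end{Mlem}

\begin{theorem}\label{Thm:sheet}
Let $\tau_0<\tau<1$ and $\eps>0$. There is a $(\tau,u)$-sheet $\Psi$, with $u$ rising or zero, whose gradient is bounded on the $\tau$-cube of $y$. Moreover, $x$ determines $B=(y^{[\tau]},\Psi)$, and
\begin{equation}\label{Eq:fills}
\dd(x^{[1]}\mid B)\geq m(1-\tau)+1-u-\eps.
\end{equation}
\end{theorem}

\begin{proof}[Proof, assuming the main lemmas]
The monotone function $T$ is differentiable almost everywhere. So the main lemmas give $T(u)=\tau_0$ for almost every $u$ with $\kappa'(u)>0$. Choose such a $u$ with $\kappa(u)\geq\kappa(1)-\eps$. If $\kappa(1)=0$, choose $u=0$ instead.

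If $u\leq\tau$, take $\Psi=z^{[u]}$. Otherwise take a rounded $(\tau,u)$-sheet. Differentiating \eqref{Eq:contains} shows that each $\nabla\Psi(y)\cdot\dot\alpha_a(t_a)$ is bounded. So $\nabla\Psi$ is bounded at $y$, and by \eqref{Eq:generic} on the whole cube.

In both cases $\Psi$ and $z^{[u]}$ are equivalent over $y$. Hence $\dd(z^{[1]}\mid y,B)\geq1-u-\eps$. Lemma~\ref{Lem:multilinear} gives $\dd(y^{[1]}\mid B)=m(1-\tau)$, and \eqref{Eq:fills} follows.
\end{proof}

\section{The proof of Main Lemma 1}\label{Sec:ML1}

Since $\kappa'(u)>0$, condition \eqref{Eq:steep} holds for some $c>0$. In this section $C$ depends only on $n,D,c$. Let $\tau$ be slightly larger than $T(u)$, let $\Psi$ be a rounded $(\tau,u)$-sheet, and let $\eps>0$ be small in terms of $C$, $u$ and $T(u)-\tau_0$. It suffices to construct a $(\tau-\eps/2,u-C\eps)$-sheet.

We regard $\Psi$ as part of $p$, and mark the entries of a copy $p'$ with primes. We work over a number $K\lessapprox1$ that bounds the curves and their speeds on $[-1,2]$. A \textit{$\sigma$-neighbor} of $p$ is a copy of $p$ over $(A_a,t_a^{[\sigma]})$, for some $a$. A \textit{$\sigma$-chain} is a sequence of successive $\sigma$-neighbors. No independence is required. We first show that chains escape from any hypersurface.

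\begin{lem}\label{Lem:escape}
Let $\tau_0<\sigma<2$, and let the object $R$ be a polynomial on $\R^m$. There is a $\sigma$-chain of at most $m$ steps from $p$ to some $p'$ with $|R(y')|\approx\sup_{B(y,\delta^\sigma)}|R|$.
\end{lem}

\begin{proof}
Rescale the ball to unit size, and normalize $R$ to have supremum $1$. Let bars denote reduction to the field $\{\nu\geq0\}/\{\nu>0\}$, which has characteristic zero. Let $L$ be the subfield generated by the coefficients of $\bar R\neq0$.

Suppose that the chain has reached $p_i$. Let $I_i\subset L[Y_1,\dots,Y_m]$ be the prime ideal of polynomials vanishing at $\bar y_i$. If $I_i\neq0$, take a nonzero $N\in I_i$ of least degree. Then $\nabla N(\bar y_i)\neq0$. So one of the $m$ velocities $v=\dot\alpha_a(t_a)$ of $p_i$ has $\nabla N(\bar y_i)\cdot\bar v\neq0$.

Let $p_{i+1}$ be an independent $\sigma$-neighbor along that curve. Then $\bar y_{i+1}=\bar y_i+\bar s\bar v$, where $\bar s$ is transcendental over $L(\bar y_i,\bar v)$ by \eqref{Eq:generic}. Members of $I_{i+1}$ therefore vanish on the whole line through $\bar y_i$ with direction $\bar v$. Hence $I_{i+1}\subset I_i$ and $N\notin I_{i+1}$. A strictly decreasing chain of prime ideals has at most $m$ steps. So $I_i=0$ for some $i\leq m$, and then $\bar R(\bar y_i)\neq0$.
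\end{proof}

Put $\sigma=\tau-\eps$. The \textit{arcs} of $p'$ are the $\delta^{P-1}$-neighborhoods of the sets $\{\gamma_a'(t):|t-t_a'|\leq\delta^\sigma\}$. They connect $x'$ to the points of all $\sigma$-neighbors of $p'$. Let $Q$ be a cube of side $\approx\delta^\sigma$ centered at $y^{[\tau]}$, so large that $Q\times[-K,K]$ contains all arcs along $\sigma$-chains of at most $2m+2$ steps from $p$.

\begin{lem}\label{Lem:container}
There is a closed semialgebraic set $S\subset Q\times[-K,K]$, determined by $(y^{[\tau]},\Psi)$, such that $|S|\leq\delta^{m\tau+u-C\eps}$ and $S$ contains the arcs of every $p'$ reached from $p$ by a $\sigma$-chain of at most $2m+1$ steps.
\end{lem}

\begin{proof}
Call a closed semialgebraic set $S\subset Q\times[-K,K]$ an \textit{$e$-container} if $(y^{[\tau]},\Psi)$ determines it and $|S|\lessapprox\delta^{m\tau+u-e}$. We include $Q$ in the description of $S$. The vertical $\delta^{u-\eps}$-neighborhood of the graph of $\Psi$ over the $\tau$-cube is an $\eps$-container that contains $x$. So it suffices to prove the following claim and apply it $2m+2$ times.

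\smallskip
\noindent\textit{Claim.} For every $e$-container $S$ with $e\geq\eps$ small, there is a $Ce$-container that contains $S$ and the arcs of every copy $p'$ with $x'\in S$.
\smallskip

Let $x'\in S$. By \eqref{Eq:sheetdet},
\begin{equation}\label{Eq:cheap}
\dd(y',z'^{[u]}\mid S)\geq\dd(y,z^{[u]})-\dd(S)\geq m(P-\tau).
\end{equation}
We first show that $y'$ is almost random over $S$. Let $v\in[0,u]$ be the minimum of $u$ and $\nu(|S_{y'}|)$, where $S_{y'}$ is the vertical fiber. This fiber has boundedly many components, so $(S,y')$ determines $z'^{[v]}$. By \eqref{Eq:steep},
\[
\dd(z'^{[u]}\mid y',S)\leq(1-c)(u-v).
\]
If $v<u$, the base points with a fiber at least comparably long form a set of measure $\lessapprox|S|\delta^{-v}$. Then \eqref{Eq:count} gives $\dd(y'\mid S)\leq m(P-\tau)+e-(u-v)$. Comparing with \eqref{Eq:cheap}, we find $u-v\leq e/c$. Using \eqref{Eq:cheap} again,
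\begin{equation}\label{Eq:almost}
\dd(y'\mid S)\geq m(P-\sigma)-e_1,\qquad e_1=m\eps+e/c.
\end{equation}

Apply Lemma~\ref{Lem:bands} to $S$ with $a=2e_1$. By \eqref{Eq:almost} and \eqref{Eq:count}, $y'$ avoids the exceptional set. Put $\tau_1=\sigma+2a\geq\tau$. We obtain a polynomial $G$, determined by $(S,y'^{[\tau_1]})$, with $z'=G(y')+\Oo(\delta^{u-e-a})$. Over $B(y',\delta^{\tau_1})$, its graph lies within vertical distance $\Oo(\delta^{u-e-a})$ of $S$.

Let $u_1$ maximize $\kappa(v)-cv/2$ on $[0,u-e-a]$. Then \eqref{Eq:steep} holds at $u_1$ with constant $c/2$. Comparing with the right endpoint and using \eqref{Eq:steep} at $u$ gives $u-u_1\leq2(e+a)/c$. By \eqref{Eq:almost},
\[
\dd(y'\mid G,y'^{[\tau_1]})\geq m(P-\tau_1)-e_1.
\]
So Lemma~\ref{Lem:two} applies to $\Psi'$ and $G$ on the $\tau_1$-cube of $y'$, at precision $u_1$. It shows that $G-\Psi'=\Oo(\delta^{u-Ce})$ on $B(y',\delta^{\tau+Ce})$.

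Increase $C$, and let $S'$ be the vertical $\delta^{u-Ce}$-neighborhood of $S$. By \eqref{Eq:contains}, each $\gamma_a'$ stays in $S'$ for $|t-t_a'|\leq\delta^{\tau+Ce}$. So do its translates by at most $\delta^{P-1}$. The set $S'$ does not depend on $p'$, and $|S'|\leq\delta^{m\tau+u-Ce}$. Apply Lemma~\ref{Lem:KR} to $S'$ with $\lambda=\delta^{Ce+\eps}$. The closure of the resulting set, intersected with $Q\times[-K,K]$, is the required container.
\end{proof}

\begin{proof}[Proof of Main Lemma~\ref{ML1}]
Apply Lemma~\ref{Lem:bands} to the set $S$ of Lemma~\ref{Lem:container}, with $a=\eps/6$. Let $X$ be the exceptional set, and let $R$ be a nonzero polynomial vanishing on its boundary. Every point of $X$ is within $\Oo(\delta^{\sigma+a/m})$ of that boundary. So Lemma~\ref{Lem:escape} gives a $\sigma$-chain of at most $m$ steps from $p$ to some $p_1$ with $y_1\notin X$.

Put $\sigma'=\sigma+3a=\tau-\eps/2$. Consider a $\sigma'$-chain of at most $m+1$ steps from $p_1$ to $p''$. Its points are joined to $x_1$ by pieces of arcs, which lie in $S$ over $B(y_1,\delta^{\sigma+2a})$. So the polynomial $G$ given by Lemma~\ref{Lem:bands} at $x_1$ satisfies
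\begin{equation}\label{Eq:allchains}
z''=G(y'')+\Oo(\delta^{u-C\eps})\quad\text{for every such }p''.
\end{equation}
By (D3), this property passes to all copies of $(p_1,G)$. Since $p_1$ is a copy of $p$, we may assume that it holds for $(p,G)$.

Fix $b\leq m$, and let $(p',G')$ be an independent copy of $(p,G)$ over $(A_b,t_b^{[\sigma']})$. At the end of every $\sigma'$-chain of at most $m$ steps from $p'$, both $G$ and $G'$ satisfy \eqref{Eq:allchains}. By Lemma~\ref{Lem:escape}, $G-G'=\Oo(\delta^{u-C\eps})$ on the $\sigma'$-cube. By \eqref{Eq:agree}, the rounding of $G$ to precision $u-C\eps$ on this cube is determined by $(A_b,t_b^{[\sigma']})$. As $b$ was arbitrary, this rounding is a $(\sigma',u-C\eps)$-sheet.
\end{proof}

\section{The proof of Main Lemma 2}\label{Sec:ML2}

Suppose that the set in Main Lemma~\ref{ML2} has positive measure.

\textbf{Step (i): freezing the directions.} Let $\eps_j=4^{-j}$. Let $V_j$ be the matrix with columns $\dot\alpha_a(t_a)$, rounded to precision $2^{-j}$. The functions
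\begin{align*}
I_j(u)&=\dd(V_j\mid y)-\dd(V_j\mid y,z^{[u]}),\\
J_j(\sigma)&=\sum_a\big[\dd(V_j\mid A_a)-\dd(V_j\mid A_a,t_a^{[\sigma]})\big]
\end{align*}
are nondecreasing and $O(2^{-j})$. So $\sum jI_j$ and $\sum jJ_j$ have finite derivatives almost everywhere. The preimage under $T$ of a null set meets $\{T'>0\}$ in a null set. Hence we can fix $u$ with $\kappa'(u)>0$ and $T'(u)>0$, such that the first sum is differentiable at $u$ and the second at $T(u)$. For every fixed $N$ we then have
\begin{equation}\label{Eq:frozen}
I_j(u+N\eps_j)-I_j(u)=o(\eps_j),\qquad J_j(T(u)+N\eps_j)-J_j(T(u))=o(\eps_j).
\end{equation}
Put $\gamma=1-\kappa'(u)$. Fix $M>1$, and take $P'>M+1$ large enough for Proposition~\ref{Prop:model} with $\eta=1$.

\textbf{Step (ii): passing to the flat model.} Let $\Psi_j$ be a rounded $(\tau_j,u)$-sheet, where $\tau_j=T(u)+\eps_j$. Put $\sigma_j=\tau_j+\eps_j$, $B_j=(\Psi_j,y^{[\sigma_j]})$, and
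\[
\tilde y=\delta^{-\sigma_j}V_j^{-1}(y-y^{[\sigma_j]}),\qquad\tilde z=\delta^{-u}(z-\Psi_j(y)),
\]
both rounded to precision $P'\eps_j$. We verify the hypotheses of Proposition~\ref{Prop:model} in the rescaled limit over $(B_j,V_j)$.

On the $\sigma_j$-cube of $t_a$, the curve $\alpha_a$ becomes a unit-speed line parallel to the $a$-th axis. The error is $\Oo(\delta^{2^{-j}}+\delta^{\tau_0})$, which is negligible at precision $P'\eps_j$. By \eqref{Eq:contains}, the polynomial $\delta^{-u}(\beta_a-\Psi_j\circ\alpha_a)$ is bounded on the $\tau_j$-cube of $t_a$. On the $\sigma_j$-cube, it therefore agrees to precision $P'\eps_j$ with a Taylor polynomial of degree $\lceil P'\rceil$. Write this Taylor polynomial as $f_a(\tilde y_a)$, and round $f_a$ to precision $P'\eps_j$.

Both $B_j$ and $\ell_a=(\tilde y_{-a},f_a)$ are determined by $(A_a,t_a^{[\sigma_j]},V_j)$. By the second part of \eqref{Eq:frozen}, $\tilde y_a$ is random over $\ell_a$ in the rescaled limit.

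Next let $v\leq P'$, and put $\sigma_j^*=\sigma_j+P'\eps_j$. The pair $(\tilde z,B_j)$ is $\sigma_j^*$-stable. By Lemma~\ref{Lem:multilinear} and \eqref{Eq:sheetdet},
\begin{equation}\label{Eq:flat}
\dd(\tilde z^{[v\eps_j]}\mid y^{[\sigma_j^*]},B_j)=\dd(z^{[u+v\eps_j]}\mid y,z^{[u]})=\gamma v\eps_j+o(\eps_j).
\end{equation}
By the first part of \eqref{Eq:frozen}, adding $(y,V_j)$ to the condition lowers this by $o(\eps_j)$. The same is then true if we add only $V_j$. This is the last hypothesis of the proposition.

We obtain polynomials $G_j$ of a fixed degree. In the rescaled limit, $\tilde z=G(\tilde y)$ to precision $M$, and each $\tilde y_a$ is random beyond $1$ over $(\ell_a,G)$. So $\tilde y$ is random beyond $1$ over $G$. By \eqref{Eq:generic}, the graph of $G$ contains each of the $m$ curves to precision $M$ on the $1$-cube.

\textbf{Step (iii): making the new sheet stable.} We still have to remove $V_j$ and the errors $o(\eps_j)$ from the conclusion. Put $\sigma_j'=\sigma_j+\eps_j$ and $B_j'=(\Psi_j,y^{[\sigma_j']})$. Let $\hat y=\delta^{-\sigma_j'}(y-y^{[\sigma_j']})$, rounded to precision $(P'-1)\eps_j$. Express $G_j$ in the variable $\hat y$, and round it to precision $M\eps_j$.

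Pass to the rescaled limit over $(B_j')$. There $\hat y$ is random over $G$, and $\dd^*(\tilde z^{[v]}\mid\hat y)=\gamma v$ by \eqref{Eq:flat}. So Lemma~\ref{Lem:determine} gives $\dd^*(G)=\gamma M$.

Fix $a$. For each $j$, let $(p_j',G_j')$ be an independent copy of $(p,G_j)$ over $(A_a,t_a^{[\sigma_j']},B_j')$. Its point lies on the $a$-th curve of $p$, so $\tilde z'=G(\hat y')$ to precision $M$. Therefore
\[
\dd^*(\hat y'\mid G)\geq\dd^*(\hat y',\tilde z'^{[M]})-\dd^*(G)=m(P'-1).
\]
Thus $\hat y'$ is random over $G$, as well as over $G'$. Lemma~\ref{Lem:two} with $e=0$ gives $\nu^*(G-G')\geq M$.

Now return to the original dimension $\dd$. For $\mathcal U$-almost every $j$ we have $G_j-G_j'=\Oo(\delta^{(M-1)\eps_j})$, for each choice of $a$. By \eqref{Eq:agree}, $G_j^{[(M-1)\eps_j]}$ is exactly $\sigma_j'$-stable. So $\Psi_j+\delta^uG_j^{[(M-1)\eps_j]}$, written in the variable $y$, is a $(\sigma_j',u+(M-1)\eps_j)$-sheet. Hence
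\[
T(u+(M-1)\eps_j)\leq T(u)+3\eps_j
\]
for infinitely many $j$, and $T'(u)\leq3/(M-1)$. As $M$ was arbitrary, this contradicts $T'(u)>0$. Main Lemma~\ref{ML2}, and with it Theorem~\ref{Thm:sheet}, is proved.

\section{Proof of Theorems~\ref{Thm:Main} and~\ref{Thm:multi}}\label{Sec:finish}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Put $k=n-2$. Suppose that the theorem fails for some $\eps$. Take an ultralimit of counterexamples with $\eta\to0$, $E\to\infty$ and $\delta\to0$. Then $\lambda(\F,Y)\approx1$, and $\mu(\F,Y)\gtrapprox\delta^{-\eps}\Delta_{E,\delta^\eps}(\F)$ for every standard $E$. Write $\mu(\F,Y)\approx\delta^{-\mu}$.

By averaging over translations, we may assume that the grid $\delta^{P+1}\Z^n$ has $\lessapprox\delta^{-n(P+1)}|U(\F,Y)|$ points in the union, and that there are $\approx\delta^{-n(P+1)}|\F||F|$ pairs $(F,x)$ with $x$ a grid point of $Y(F)$. Take a generic pair. Then
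\[
\dd(F\mid x)\geq\mu,\qquad\dd(x\mid F)=n(P+1)-2.
\]
Write $x=(t,w)$, let $\phi$ define $F$, and put $\ee=(w-\phi(t))^{[P+1]}$. Over $F$, the coordinates of $t$ and of $\ee/\delta$ are independent and random.

Let $\theta\leq1$ be the largest precision to which $x$ determines $(\phi(0),D\phi(0))$. Choose definably a flake of $\F$ whose map $\phi_0$ has the same $1$-jet at $0$ when rounded to precision $\theta$. Each of $x$ and $F$ determines $\phi_0$, and we work over it. By Definition~\ref{Def:transversal}, all derivatives of $\phi-\phi_0$ are $\Oo(\delta^\theta)$.

Fix $0<\tau_0<\tau<\eps/(10n)$, with $\tau<1-\theta$ if $\theta<1$. Let a star denote the Taylor polynomial at $t^{[\tau_0]}$ of a fixed degree exceeding $(P+2)/\tau_0$.

If $\theta=1$, let $S$ be a suitable $\Oo(\delta)$-neighborhood of the graph of $\phi_0^*$ over the $\tau$-cube of $t$. It is determined by $x$, and it contains the part of $F$ over that cube. So $\gtrapprox\delta^{-\mu}$ flakes have this property, and $\Delta_{E,\delta^\eps}(\F)\gtrapprox\delta^{-\mu}$ for some standard $E$. This is a contradiction.

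Suppose that $\theta<1$. Apply the change of variables $(t,w)\mapsto(t,\delta^{-\theta}(w-\phi_0^*(t)))$, which has constant Jacobian. Let $\tilde x$ be the image of $x$, rounded to length $P$. Up to $\Oo(\delta^P)$, it lies on the graph of the bounded polynomial $\psi=\delta^{-\theta}(\phi^*+\ee-\phi_0^*)$.

Let $(F',\ee',\psi')$ be an independent copy over $x$. By \eqref{Eq:agree} and the maximality of $\theta$, the $1$-jets of $F$ and $F'$ at $0$ differ by $\approx\delta^\theta$. By Definition~\ref{Def:transversal}, so do their $1$-jets at $t$. Their values at $t$ differ by at most $2\delta$, so
\begin{equation}\label{Eq:angle}
|D\psi(t)-D\psi'(t)|\approx1.
\end{equation}
After permuting coordinates, $|\partial_1(\psi_1-\psi_1')(t)|\approx1$.

For $a\leq k$, let $\gamma_a$ be the curve in the graph of $\psi$ over the $a$-th coordinate line through $t$, and let $A_a=(F,\ee,t^{[\tau_0]},t_{-a},\gamma_a)$. Define $\gamma_{k+1}$ and $A_{k+1}$ in the same way from $F'$ and the first coordinate line. These data make $\tilde x=(y,z)$ a ruled point, where $z$ is the last coordinate. Apply Theorem~\ref{Thm:sheet} with $\tau$ in place of $\eps$. Since $\ee/\delta$ is random, $\kappa$ is constant on $[1-\theta,1]$. So $u\leq1-\theta$.

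By stability, each $t_a$ is random beyond $\tau$ over $(F,\ee,t_{-a},\Psi)$. Hence $t$ is random beyond $\tau$ over $(\psi,\Psi)$. By \eqref{Eq:generic},
\begin{equation}\label{Eq:flakein}
\psi_2(s)-\Psi(s,\psi_1(s))=\Oo(\delta^u)\quad\text{for }s\text{ in the }\tau\text{-cube of }t.
\end{equation}
The rescaled flake has thickness $\delta^{1-\theta}\leq\min\{\delta^u,\delta^\tau\}$, and $\nabla\Psi$ is bounded. So, for some $K\approx1$, its part over this cube lies in
\begin{equation}\label{Eq:S}
S=\{(y',z'):|y'-y^{[\tau]}|_\infty<K\delta^\tau,\ |z'-\Psi(y')|<K\delta^u\}.
\end{equation}

We count the flakes with this property. They form a set that is definable from $B$ and contains $F$. We have $\dd(\tilde x^{[1]}\mid F,B)\leq k(1-\tau)+2\theta$, and $x$ determines $B$. By \eqref{Eq:fills},
\begin{equation}\label{Eq:many}
\begin{split}
\dd(F\mid B)&\geq\dd(F\mid x)+\dd(\tilde x^{[1]}\mid B)-\dd(\tilde x^{[1]}\mid F,B)\\
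&\geq\mu+2(1-\theta)-u-2\tau.
\end{split}
\end{equation}
Each of these flakes has at least a fraction $\delta^{k\tau}\geq\delta^\eps$ of its volume in $S$. This part has volume $\gtrapprox\delta^{k\tau+2(1-\theta)}$, while $|S|\approx\delta^{(k+1)\tau+u}$. Undoing the change of variables, we get $\Delta_{E,\delta^\eps}(\F)\gtrapprox\delta^{-\mu+\tau}$ for some standard $E$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:multi}]
Again take an ultralimit of counterexamples. If (B) fails, let $U'$ be the uncovered part of $U$. Otherwise let $U'=U$. Then $|U'|\approx|U|$. After a translation, $U'$ contains at least $\delta^{-nP}|U'|$ points of $\delta^P\Z^n$. Let $x$ be a generic one. For each $a$, let $T_a$ be generic among the tubes of $\T_a$ containing $x$. Write $|\T_a||T|/|U|\approx\delta^{-\mu_a}$. The hypotheses give
\[
\dd(T_a\mid x)\geq\mu_a,\qquad\dd(x\mid T_a)=nP-(n-1).
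\]
So $x_a$ is random over $T_a$ and the rounded offset of $x$ from its core. Choose $\tau_0<\tau<\eps/(10n)$. The Taylor polynomials of the translated cores at $x_a^{[\tau_0]}$ make $x$ a ruled point.

Apply Theorem~\ref{Thm:sheet} with $\tau$ in place of $\eps$, and define $S$ by \eqref{Eq:S}. For suitable $K$, it contains the $1$-cube of $x$ and a piece of each $T_a$ of length $\delta^\tau$. By \eqref{Eq:fills}, $|N_\delta(U)\cap S|\gtrapprox\delta^\tau|S|$. So $x$ is covered, and (B) cannot have failed. As in \eqref{Eq:many},
\[
\dd(T_a\mid B)\geq\mu_a+m(1-\tau)+1-u-\tau-(1-\tau).
\]
The pieces have volume $\approx\delta^{\tau+m}$, and $|S|\approx\delta^{m\tau+u}$. Hence $\Delta_{E,\delta^\eps}(\T_a)\gtrapprox\delta^{-\mu_a+\tau}$ for some standard $E$. So (A) cannot have failed either.
\end{proof}

\section{Applications}\label{Sec:applications}

\subsection{Flat flakes and the convex Wolff axioms}

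\begin{proof}[Proof of Theorem~\ref{Thm:flat}]
Split the flakes into boundedly many classes and enlarge them by a constant factor. We may then assume that they come from the transversal family of bounded affine maps. Run the proof of Theorem~\ref{Thm:Main} on an ultralimit of counterexamples, in which $\mu\geq\eps$. The change of variables is now affine. If $\theta=1$, then $\gtrapprox\delta^{-\mu}$ flakes lie in one convex set of volume $\approx|F|$, which is impossible. So $\theta<1$.

We claim that the rescaled flake $F$ lies in a convex set $W$, determined by $B$, with $|W|\lessapprox\delta^{u-3\tau}$. If $u\leq3\tau$, take a bounded box. Otherwise take two independent copies of $(F,\ee,\psi)$ over $(x,B)$. All three flakes satisfy \eqref{Eq:flakein}. Since $x$ determines $B$, each pair satisfies \eqref{Eq:angle}. Differentiating \eqref{Eq:flakein} once shows that the derivatives of their first components $\psi_1$ already differ by $\approx1$.

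Differentiating twice shows that $D^2\Psi(y)$ is $\Oo(\delta^{u-2\tau})$ on three hyperplanes of $\R^m$, with pairwise angles $\approx1$. A nonzero quadratic form over a field cannot vanish on three distinct hyperplanes. Applied over $\{\nu\geq0\}/\{\nu>0\}$, this gives $D^2\Psi(y)=\Oo(\delta^{u-2\tau})$. By \eqref{Eq:generic}, the same bound holds on the $\tau$-cube. So $\Psi$ is within $\Oo(\delta^u)$ of an affine function there. By \eqref{Eq:flakein}, the whole rescaled flake lies in a slab of thickness $\Oo(\delta^{u-\tau})$. This proves the claim.

By \eqref{Eq:many}, $\sum_{F\subset W}|F|\gtrapprox\delta^{-\mu+5\tau}|W|$. This contradicts the hypothesis, as $5\tau<\eps\leq\mu$.
\end{proof}

\subsection{Nikodym sets in analytic three-manifolds}
We need the Remez inequality for analytic families. If $J(\omega,t)$ is real-analytic near $\Omega_0\times[0,1]$, with $\Omega_0$ compact, then there are $c,N>0$ such that
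\begin{equation}\label{Eq:Remez}
\int_I|J(\omega,t)|\,dt\geq c|I|^N\sup_{t\in[0,1]}|J(\omega,t)|
\end{equation}
for all $\omega\in\Omega_0$ and all measurable $I\subset[0,1]$. This standard fact follows from Cartan's lemma and the uniform doubling inequality given by finiteness of the Bautin index; see \cite{RY}.

\begin{proof}[Proof of Theorem~\ref{Thm:Nikodym}]
Take $M_0$ well inside a small analytic coordinate cube. Each geodesic of $M_0$ extends to a graph of bounded slope over one of the three axes. After rescaling, the graphs over a given axis lie in an analytic transversal family $\phi_p$, indexed by a compact semialgebraic set of $1$-jets $p$. By Fubini's theorem, there are an axis and a time $t_0$ with the following property: the points $\phi_p(t_0)$, for those curves that meet $X$ in positive length, form a set of positive area.

Let $\F$ be any set of tubes from this family whose points $\phi_p(t_0)$ are $2\delta$-separated. We verify the polynomial Wolff axioms by the argument of \cite{KR}. Let $S$ have complexity at most $E$. Let $\mathcal A$ be the set of pairs $(p,\ee)$ with $|\ee|\leq\delta$ for which the graph of $\phi_p+\ee$ spends time at least $\lambda/2$ in $S$. The set $Z=\{\phi_p(t_0)+\ee:(p,\ee)\in\mathcal A\}$ satisfies
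\[
|Z|\gtrsim\lambda\delta^2\,\#\{F\in\F:|F\cap S|\geq\lambda|F|\}.
\]
These sets are definable in the o-minimal structure $\R_{\rm an}$; see \cite{vdD}. Choose a definable section $w\mapsto(p(w),\ee(w))$ over $Z$, and put $\Phi_t(w)=\phi_{p(w)}(t)+\ee(w)$.

For almost every $w$, the Jacobian $\det D\Phi_t(w)$ equals $1$ at $t=t_0$. As a function of $t$, it is a linear combination of the $2\times2$ minors of $D_{p,\ee}(\phi_p(t)+\ee)$. So \eqref{Eq:Remez} applies, with $\omega$ consisting of $p$ and the normalized coefficients. The number of isolated points in a fiber of $\Phi_t$ is bounded in terms of $E$. The area formula gives $\lambda^N|Z|\leq C_E|S|$. Therefore $\Delta_{E,\lambda}(\F)\leq C_E\lambda^{-N-1}$, with $N$ independent of $E$.

Cover $X$ by small balls, and let $X_i$ be the union of those with radius comparable to $2^{-i}$. For some large $i$, the curves spending time $\gtrsim i^{-2}$ in $X_i$ have points $\phi_p(t_0)$ filling area $\gtrsim i^{-2}$. Put $\delta=2^{-i}$. Choose $\gtrsim i^{-2}\delta^{-2}$ such curves that are $2\delta$-separated at $t_0$, and shade their tubes by $N_{2\delta}(X_i)$. Theorem~\ref{Thm:Main} gives $|N_{2\delta}(X_i)|\geq\delta^{(N+3)\eps}$, provided the balls are small enough in terms of $\eps$. So the cover has $\gtrsim\delta^{-3+(N+3)\eps}$ balls of radius comparable to $\delta$. Hence $\dim_HX=3$.
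\end{proof}

\appendix

\section{Semialgebraic lemmas and the Furstenberg input}\label{Appendix}

We use quantifier elimination, definable choice and cell decomposition, for which see \cite{vdD}. The first lemma is the Jacobian argument of Katz and Rogers \cite{KR}. Its exponent does not depend on the complexity of $S$.

\begin{lem}\label{Lem:KR}
Let $S\subset\R^n$ be semialgebraic and let $0<\lambda\leq1$. Let $S^+$ be the union of the sets $\gamma([-1,1])$, over all polynomial curves $\gamma$ of degree at most $D$ with $\gamma([-\lambda,\lambda])\subset S$. Then $S^+$ is semialgebraic, contains $S$, and satisfies $|S^+|\leq C\lambda^{-nD}|S|$. Here $C$ depends only on $n$, $D$ and the complexity of $S$.
\end{lem}

\begin{proof}
For $x\in S^+$, choose semialgebraically such a curve $\gamma_x$ and a time $t_x\in[-1,1]$ with $\gamma_x(t_x)=x$. Put $\Phi_s(x)=\gamma_x(st_x)$. For almost every $x$, the Jacobian $J(x,s)=\det D\Phi_s(x)$ is a polynomial in $s$ of degree at most $nD$, and $J(x,1)=1$. So the average of $|J(x,s)|$ over $s\in[0,\lambda]$ is $\gtrsim\lambda^{nD}$. For such $s$, the map $\Phi_s$ sends $S^+$ into $S$, and its fibers have boundedly many isolated points. The area formula gives $\int_{S^+}|J(x,s)|\,dx\leq C|S|$. Average this over $s$.
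\end{proof}

\begin{lem}\label{Lem:bands}
Let $Q\subset\R^m$ be a cube of side $\approx\delta^\sigma$. Let $S\subset Q\times[-K,K]$ be closed and semialgebraic, with $K\lessapprox1$, and let $a>0$. There is a semialgebraic set $X\subset Q$, determined by $(S,Q)$ and with $|X|\lessapprox\delta^a|Q|$, such that the following holds for every $(y,z)\in S$ with $y\notin X$.

Put $B=B(y,\delta^{\sigma+2a})$. The component of $S\cap(B\times\R)$ containing $(y,z)$ projects onto $B$. It lies within vertical distance $\lessapprox\delta^{-a}|S|/|Q|+\delta$ of the graph of a polynomial $G$. This polynomial is bounded on $B$ and is determined by $(S,Q,y^{[\sigma+2a]})$.
\end{lem}

\begin{proof}
Fix an integer $j>1/a$, and put $r=\delta^{\sigma+a}$. Decompose $Q$ into cells so that, over each open cell, $S$ is a finite union of disjoint bands $\{g_1\leq z\leq g_2\}$ between semialgebraic $C^j$ functions. Let $X_0$ consist of the following points:
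\begin{itemize}
\item the points of the lower-dimensional cells;
\item the points whose fiber is longer than $\delta^{-a}|S|/|Q|$;
\item the points where a boundary function $g$ has $|\partial^\beta g|>Kr^{-|\beta|}$ for some $|\beta|\leq j$.
\end{itemize}
On a line parallel to the $i$-th axis, $\partial^\beta g$ has boundedly many intervals of monotonicity. So the part of the line where $|\partial^\beta g|\leq Kr^{-|\beta|}$ and $|\partial_i\partial^\beta g|>Kr^{-|\beta|-1}$ has length $O(r)$. Together with Markov's inequality, this gives $|X_0|\lessapprox\delta^a|Q|$. By \cite{Wo}, the same bound holds for $X=N_r(X_0)\cap Q$.

If $y\notin X$, the component in question is a single band. Let $G$ be the Taylor polynomial of degree $j-1$ of its lower boundary at $y^{[\sigma+2a]}$. The remainder on $B$ is $\Oo(\delta^{aj})$. Since there are boundedly many bands, $G$ is determined as stated.
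\end{proof}

Finally we derive (D4). A \textit{$(\delta,s,C)$-set} is a nonempty set such that, for each $r\geq\delta$, its part in any $r$-ball accounts for at most a fraction $Cr^s$ of its $\delta$-covering number. Tubes are identified with squares in the plane of slopes and intercepts. We use the following case of \cite[Theorem~1.3]{OS}.

\begin{theorem}[Orponen--Shmerkin]\label{Thm:OS}
For $0<s<1$ there is $\eps_0>0$ such that the following holds for small dyadic $\delta$. Let $\mathcal P$ be a $(\delta,1,\delta^{-\eps_0})$-set of dyadic $\delta$-squares in $[0,1)^2$. Let $\mathcal T$ be a set of dyadic $\delta$-tubes which contains, for each $p\in\mathcal P$, a $(\delta,s,\delta^{-\eps_0})$-set of tubes meeting $p$. Then $\#\mathcal T\geq\delta^{-2s-\eps_0}$.
\end{theorem}

\begin{proof}[Proof of {\rm(D4)}]
Work over $b$, replace $\delta$ by $\delta^v$, and round $p$ and $\ell$ to precision $1$. Let $w$ range over the multiples of $\eps$ in $[0,1]$. Choose a definable set $\mathcal T\ni\ell$ with $\#\mathcal T\leq\delta^{-\dd(\ell)-\eps}$.

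By the definition of $\dd$, there is a set $\mathcal T(p)\subset\mathcal T$ that is definable from $p$, contains $\ell$, and has the following properties. Its lines pass within $\Oo(\delta)$ of $p$, and each $w$-cube contains at most $\delta^{-\dd(\ell\mid p,\ell^{[w]})-\eps}$ of them. Necessarily $\#\mathcal T(p)\geq\delta^{-\dd(\ell\mid p)+\eps}$. These are definable conditions on $p$.

In the same way, choose a definable set $\mathcal P\ni p$ of points satisfying these conditions, with at most $\delta^{-\dd(p\mid p^{[w]})-\eps}$ points in each $w$-cube. Then $\#\mathcal P\geq\delta^{-\dd(p)+\eps}$. By the hypotheses of (D4), $\mathcal P$ is a $(\delta,1,\delta^{-5\eps})$-set, and each $\mathcal T(p')$ with $p'\in\mathcal P$ is a $(\delta,s,\delta^{-5\eps})$-set.

Normalizing the bounds on points and slopes, and adding neighboring tubes to make the incidences exact, costs factors $\approx1$. Theorem~\ref{Thm:OS} therefore gives $\dd(\ell)+\eps\geq2s+\eps_0$ if $\eps=\eps_0/10$.
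\end{proof}

\end{document}
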